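\documentclass[a4paper]{amsart}
\usepackage{amssymb, amsmath, amsthm}

\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}

\theoremstyle{definition}
\newtheorem{deft}[subsubsection]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem*{prob}{Problem}
\newtheorem*{exam}{Example}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sing}{Sing_b}
\DeclareMathOperator{\area}{area}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}

\title[Flat Functions and Minimizers of Infinite Genus]{Flat Functions and Area-Minimizing Surfaces of Infinite Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

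\begin{document}

\begin{abstract}
We consider Plateau's problem for integral currents spanning a smooth Jordan curve in Euclidean $\R^4$. From holomorphic functions which are flat on part of the unit circle, we construct curves whose unique solution is an embedded complex curve of infinite genus. De Lellis, De Philippis and Hirsch had obtained such an example for a perturbed metric. The genus can accumulate on a set of Hausdorff dimension one, which disproves a conjectured bound on genuine boundary singularities. For complex curves with boundary of Gevrey order $s$, we show that infinite topology is possible exactly when $s>2$, and that $(s-2)/(s-1)$ is then the optimal bound for the dimension of the boundary singular set.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\Gamma$ be an oriented Jordan curve of class $\cC^\infty$ in Euclidean space. Among the integral currents with boundary $\Gamma$ there is always one of least area, and no topological type is imposed on it. Away from $\Gamma$, it is a branched minimal surface \cite{Chang}. Whether it is a classical solution of Plateau's problem, that is a surface of finite genus, depends therefore on its behavior at the boundary.

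In $\R^3$ the genus is finite, by the boundary regularity theorem of Hardt and Simon \cite{HS}. In higher codimension the question has remained open. De Lellis, De Philippis and Hirsch \cite{DDH} found a minimizer of infinite topology in $\R^4$, but for a Riemannian metric which is only close to the Euclidean one. We know of no earlier answer for the Euclidean metric. A related question concerns the size of the boundary singular set. For an $m$-dimensional minimizer, De Lellis, De Philippis, Hirsch and Massaccesi \cite{DDHM} conjectured that the \emph{genuine} boundary singularities, those which are not mere crossings of $\Gamma$ with another piece of the surface, form a set of dimension at most $m-2$. This background is detailed in subsection \ref{back}.

Our method is adapted from Thilliez's work on sectorial extensions \cite{Th}. There, an outer function provides a holomorphic function which is flat at a sharp rate. Flatness is used to absorb singular factors, and a Cauchy integral then restores holomorphy without disturbing what has been prescribed at the flat point. We use a flat function to accommodate infinitely many branch points of a two-sheeted surface over the disc. A Cauchy integral then makes one sheet holomorphic across the circle, without disturbing the branch points.

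There are three main results. The first, theorem \ref{main}, starts from a holomorphic function which is flat on a closed subset $E$ of the circle. It yields a Jordan curve in $\C^2$, as regular as that function, whose unique minimizer is a connected embedded complex curve with genus accumulating exactly on a copy of $E$. In particular, a smooth Jordan curve in Euclidean $\R^4$ need not bound any area-minimizing current of finite genus.

The second, theorem \ref{threshold}, determines the Carleman classes of boundaries for which a complex curve can have infinite topology. The criterion is the Salinas-Korenblum condition for quasianalyticity in a half-plane. On the Gevrey scale, finite topology thus extends from analytic boundaries up to the order $2$ included, and no further.

The third, theorem \ref{size}, describes the boundary singular sets of complex curves. For smooth boundaries, the non-empty ones are exactly the Beurling-Carleson sets, and each of these can be realized with all its points genuine. They can have dimension $1$, so the conjecture of \cite{DDHM} is false. For Gevrey boundaries we find the optimal bound on the dimension. The positive parts of the last two theorems are proved for complex curves only, not for arbitrary minimizers.

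\subsection*{Notation} We write $\D$ for the open unit disc and $\T$ for the unit circle. The Euclidean space $\R^{2n}$ is identified with $\C^n$, and $\omega$ is its K\"ahler form. The current of integration over an oriented curve or surface $V$ is denoted by $[V]$. The letters $C$, $c$, $\sigma$ stand for positive constants which may change from line to line.

\section{Preliminaries}

\subsection{Sequences and classes of functions}\label{classes}

A sequence $M=(M_j)_{j\geq0}$ will be called \emph{admissible} if it is non-decreasing and logarithmically convex, with $M_0=1$, and if
\begin{equation}\label{adm}
M_{j+1}\leq A^{j+1}M_j\ \text{ for some }A\text{ and all }j,\qquad \sum_{j\geq0}\frac{M_j}{(j+1)M_{j+1}}<\infty.
\end{equation}
We then have $M_jM_k\leq M_{j+k}$ and $M_j^{1/j}\to\infty$. The Carleman class $\cC_M$, on a compact interval or a circle, consists of the smooth functions $u$ such that
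\begin{equation}\label{CM}
\sup|u^{(j)}|\leq C\sigma^jj!M_j\quad\text{for all }j,
\end{equation}
with $C$ and $\sigma$ depending on $u$. For an open set $\Omega\subset\C$, the class $\cA_M(\Omega)$ consists of the holomorphic functions satisfying \eqref{CM} in $\Omega$, and $\cA^\infty(\Omega)$ of those whose derivatives are all bounded. When $\Omega$ has Lipschitz boundary, these functions extend smoothly to $\overline\Omega$. Such a function is \emph{flat} at a boundary point if it vanishes there with all its derivatives.

\begin{exam}
For $s>1$, the sequence $M_j=j!^{s-1}$ is admissible and defines the Gevrey class of order $s$. The strongly regular sequences of \cite{Th} are all admissible.
\end{exam}

Throughout, $(\cC,\cA)$ denotes either $(\cC^\infty,\cA^\infty)$ or $(\cC_M,\cA_M)$ with $M$ admissible. A curve is of class $\cC$ if it has a regular parametrization of that class. We use freely the following standard facts, see e.g. \cite{Rainer}. The classes are algebras, stable under differentiation and composition. The class $\cC$ contains cut-off functions, as well as the reciprocal of any of its zero-free elements.

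\begin{lem}\label{cauchy}
Let $\gamma\subset\C$ be a compact embedded oriented arc of class $\cC$, and let $b$ be a function of class $\cC$ on $\gamma$ which vanishes near the endpoints. Then
\[
H(z)=\frac1{2\pi i}\int_\gamma\frac{b(\zeta)}{\zeta-z}\,d\zeta
\]
belongs to $\cA(\C\setminus\gamma)$. It is smooth up to $\gamma$ from the left and from the right, and the respective boundary values satisfy $H_+-H_-=b$.
\end{lem}

\begin{proof}
Let $\zeta(t)$ parametrize $\gamma$, and put $a=1/\zeta'$ and $L=a\,d/dt$. Integration by parts shows that $H^{(j)}$ is the Cauchy integral of $L^jb$. The Plemelj-Privalov theorem gives the one-sided boundary values, the jump relation, and the bound
\[
\sup|H^{(j)}|\leq C\big(\sup|L^jb|+\sup|L^{j+1}b|\big).
\]
This settles the smooth case. Suppose now that $a$ and $b$ satisfy \eqref{CM}. The function $L^jb$ is a sum of products $a^{(k_1)}\cdots a^{(k_j)}b^{(k_0)}$ with $k_0+\dots+k_j=j$, and $M_{k_0}\cdots M_{k_j}\leq M_j$. Hence $|L^jb|/M_j$ is at most the value at $t=0$ of the same expression formed with $a=b=C/(1-\sigma t)$. That value is
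\[
C^{j+1}\sigma^j\cdot1\cdot3\cdots(2j-1)\leq C(2C\sigma)^jj!.
\]
The first condition in \eqref{adm} takes care of the shift from $j$ to $j+1$.
\end{proof}

\subsection{Currents and complex curves}

Let $\Gamma$ be a smooth oriented Jordan curve in $\C^n$, $n\geq2$. A \emph{minimizer} for $\Gamma$ is an integral current of least mass among those with compact support and boundary $[\Gamma]$.

\begin{deft}
A \emph{complex curve spanning} $\Gamma$ is a bounded, closed analytic subset $V$ of $\C^n\setminus\Gamma$, of pure dimension one and finite area, such that $\partial[V]=[\Gamma]$. A point $p\in\Gamma$ is \emph{regular} if, near $p$, the set $V\cup\Gamma$ is a smooth embedded surface with boundary $\Gamma$. The other points of $\Gamma$ form the closed set $\Sing V$.
\end{deft}

As in \cite{DDHM}, a point $p\in\Sing V$ is of \emph{crossing type} if, near $p$, the current $[V]$ splits without cancellation of mass as $T_1+T_2$, where $T_1$ has no boundary and $p$ is a regular boundary point of $T_2$. Otherwise $p$ is a \emph{genuine} singularity. The following proposition is classical.

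\begin{prop}\label{calib}
If $V$ is a complex curve spanning $\Gamma$, then $[V]$ is the unique minimizer for $\Gamma$.
\end{prop}

\begin{proof}
Let $T$ be a competitor. Since $\omega$ is exact, Wirtinger's inequality shows that the mass of $T$ is at least $T(\omega)=[V](\omega)=\area V$. In case of equality, almost all tangent planes of $T$ are positively oriented complex lines. King's theorem \cite{King} then says that $T$ is a holomorphic chain in $\C^n\setminus\Gamma$. By Harvey and Lawson \cite{HL}, there is at most one such chain with compact support, finite mass and boundary $[\Gamma]$.
\end{proof}

\section{Flat functions in the disc}

\subsection{Background on boundary flatness}

\begin{deft}
A non-empty closed set $E\subset\T$ is a \emph{flatness set} for $\cA$ if some non-zero $G\in\cA(\D)$ is flat at each point of $E$ and has no zero on $\T\setminus E$.
\end{deft}

A flatness set has length zero, since $\log|G|$ is integrable on $\T$. A non-empty closed set $E\subset\T$ is a \emph{Beurling-Carleson set} if $\log\dist(\cdot,E)$ is integrable on $\T$, see \cite{Carleson}. Taylor and Williams \cite{TW} proved that every such set is a flatness set for $\cA^\infty$, with $G$ an outer function.

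For Carleman classes we rely on a theorem of Salinas \cite{Sal} and Korenblum \cite{Kor}, see also \cite{JSS}. It states that $\cA_M(\{\Re z>0\})$ contains a non-zero function flat at $0$ if and only if
\begin{equation}\label{K}
\sum_{j\geq0}\Big(\frac{M_j}{(j+1)M_{j+1}}\Big)^{1/2}<\infty.
\end{equation}
For the Gevrey class of order $s$, condition \eqref{K} means $s>2$.

\begin{lem}\label{point}
If \eqref{K} holds, then $\{1\}$ is a flatness set for $\cA_M$. If \eqref{K} fails, a function of class $\cA_M$ in a disc which is flat at a boundary point vanishes identically.
\end{lem}

\begin{proof}
Let $G_0\not\equiv0$ be of class $\cA_M$ in the half-plane and flat at $0$. The circles $|z-r|=r$, $r>0$, meet each other only at $0$, and $G_0$ has countably many zeros in the open half-plane. For a suitable $r$, the function $G(z)=G_0(r(1-z))$ therefore proves the first assertion. For the second, we may assume that the disc is $|z-\frac12|<\frac12$ and that the point is $0$. We compose with $z/(z+1)$, which maps the half-plane onto this disc and whose derivative of order $j$ is bounded there by $j!$.
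\end{proof}

\subsection{Outer functions flat on a Cantor set}

For a strongly regular sequence with growth index greater than $1$, a function flat at one point is given by theorem 2.3.1 of \cite{Th}. It is defined in a sector wider than a half-plane, and the extra room allows Cauchy estimates up to the boundary. In the Gevrey case it is $\exp(-z^{-1/(s-1)})$. We run the same argument after averaging the exponent over a Cantor set. Exponents of this kind are familiar, compare \cite{Hirsch}, and the uniqueness sets of Gevrey classes are studied in full in \cite{Hru}.

\begin{lem}\label{cantor}
Let $s>2$ and $0\leq\delta<(s-2)/(s-1)$. The Gevrey class of order $s$ has a flatness set of Hausdorff dimension $\delta$.
\end{lem}

\begin{proof}
Put $\alpha=s-1$ and $\kappa=\delta+1/\alpha$, so that $\kappa<1$. Let $E\subset\T$ be the image under $t\mapsto e^{it}$ of a self-similar Cantor set of dimension $\delta$ in $[0,1]$, or a point if $\delta=0$. Its natural probability measure $\mu$ gives mass at least $cr^\delta$ to any disc of radius $r\leq2$ centered on $E$. Define
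\[
G=e^{-u},\qquad u(z)=\int_E(1-\bar\zeta z)^{-\kappa}\,d\mu(\zeta),
\]
and fix $\eta\in(0,1)$ with $\kappa(\frac\pi2+\arcsin\eta)<\frac\pi2$.

Let $z_0\in\overline\D\setminus E$, $d=\dist(z_0,E)$ and $|z-z_0|\leq\eta d$. For $\zeta\in E$, the number $1-\bar\zeta z_0$ has non-negative real part and modulus $|\zeta-z_0|\geq d$. Hence $1-\bar\zeta z$ has argument at most $\frac\pi2+\arcsin\eta$ in absolute value, and modulus at most $2|\zeta-z_0|$. So $u$ is holomorphic in this disc, and
\[
\Re u(z)\geq c\int_E|\zeta-z_0|^{-\kappa}d\mu(\zeta)\geq c\,d^{\delta-\kappa}=c\,d^{-1/\alpha}.
\]
Cauchy's inequality gives
\[
|G^{(j)}(z_0)|\leq j!\,(\eta d)^{-j}\exp(-cd^{-1/\alpha})\leq\sigma^jj!^{1+\alpha}.
\]
The middle term tends to $0$ with $d$, so $G$ is flat on $E$. It has no other zero in $\overline\D$.
\end{proof}

\subsection{Insertion of zeros}

We now let the flat function absorb a Blaschke product.

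\begin{lem}\label{zeros}
Let $E$ be a flatness set for $\cA$. There is $f\in\cA(\D)$, with $f(0)\neq0$, whose zero set on $\T$ is $E$ and whose zeros in $\D$ accumulate at every point of $E$.
\end{lem}

\begin{proof}
Let $G$ be as in the definition. Dividing it by a power of $z$, we may assume $G(0)\neq0$. Choose a sequence $(\zeta_k)_{k\geq1}$ in $E$ having every point of $E$ as a cluster point, and put
\[
\eta_k=2^{-k},\qquad\rho_k=1-\eta_k,\qquad b_k(z)=\frac{\rho_k-\bar\zeta_kz}{1-\rho_k\bar\zeta_kz},\qquad B=\prod_{k\geq1}b_k.
\]
Let $z_0\in\overline\D\setminus E$ and $d=\dist(z_0,E)$. We have
\[
|1-\rho_k\bar\zeta_kz_0|\geq\max(\eta_k,d-\eta_k)\geq\tfrac12\max(\eta_k,d).
\]
In the disc $|z-z_0|\leq d/4$ we thus get $|1-\rho_k\bar\zeta_kz|\geq\frac14\max(\eta_k,d)$. Hence the product converges there, and $|b_k'|\leq32\eta_k/\max(\eta_k,d)^2$. Since $|b_k(z_0)|\leq1$, it follows that
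\[
|b_k(z)|\leq1+8\min(\eta_k/d,\,d/\eta_k).
\]
The sum of these minima over $k$ is at most $4$. So $|B|\leq e^{32}$ in the disc, and $|B^{(l)}(z_0)|\leq e^{32}l!\,(4/d)^l$.

On the other hand, Taylor's formula at a nearest point of $E$ gives
\[
|G^{(j-l)}(z_0)|\leq\frac{d^l}{l!}\sup_\D|G^{(j)}|\quad\text{for }0\leq l\leq j.
\]
By the Leibniz formula, $f=GB$ satisfies $\sup_\D|f^{(j)}|\leq e^{32}5^j\sup_\D|G^{(j)}|$, so that $f\in\cA(\D)$. Finally $|B|=1$ on $\T\setminus E$, $B(0)\neq0$, and $f$ vanishes on $E$ and at the points $\rho_k\zeta_k$.
\end{proof}

\section{Minimizers of infinite genus}

\subsection{Background on the topology of minimizers}\label{back}

Fleming \cite{Fl} constructed a rectifiable, non-smooth Jordan curve in $\R^3$ whose minimizer has infinite genus. For smooth curves this cannot happen in $\R^3$ \cite{HS}, nor in any dimension when the curve lies on the boundary of a uniformly convex body \cite{Allard}. White \cite{White} conjectured that it cannot happen for real-analytic curves.

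Flat holomorphic functions entered the subject with Gulliver's example of a boundary branch point \cite{Gul}. They are used in \cite{DDHM} to produce two minimizers in $\R^4$ with smooth boundary. One is a holomorphic disc with infinitely many double points accumulating at a boundary point. The other is a union of two discs, with a set of crossing type singularities of dimension one. In \cite{DDH}, the double points are replaced by small necks. The resulting surface is no longer holomorphic, and the metric is changed so that it becomes calibrated.

We also turn double points into necks, but we do so inside the class of complex curves. This is easy for a two-sheeted cover of the disc. The boundary of that cover, however, touches itself wherever the necks accumulate. The point of the proof is to remove these self-contacts while keeping the necks.

\subsection{The main theorem}

\begin{thm}\label{main}
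Let $E$ be a flatness set for $\cA$. There exist a Jordan curve $\Gamma\subset\C^2$ of class $\cC$ and a connected complex submanifold $\Sigma$ of $\C^2\setminus\Gamma$, spanning $\Gamma$, with the following properties.\\
(a) The current $[\Sigma]$ is the unique minimizer for $\Gamma$ in Euclidean $\R^4$.\\
(b) The first coordinate maps an open arc of $\Gamma$ containing $\Sing\Sigma$ diffeomorphically onto an arc of $\T$, and it maps $\Sing\Sigma$ onto $E$.\\
(c) Each point of $\Sing\Sigma$ is a genuine singularity, and $\Sigma$ has infinite genus in each of its neighborhoods.
\end{thm}

\begin{proof}
After a rotation, we may write $E=\{e^{it}\,;\,t\in E_0\}$ with $E_0$ a compact subset of $(-t_0,t_0)$ and $t_0<\pi$. Let $f$ be given by lemma \ref{zeros}. Denote its distinct zeros in $\D$ by $a_1,a_2,\dots$ and their multiplicities by $m_1,m_2,\dots$ The proof has five steps.

\smallskip
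\noindent(i) \textit{Opening the singular points of the curve $w^2=zf(z)^2$.}
Choose open discs $\Delta_k$, centered at $a_k$ and of radius $r_k\leq2^{-k}(1-|a_k|)$, whose closures are disjoint and do not contain $0$. They accumulate only on $E$. The set $K=\overline\D\setminus\bigcup_k\Delta_k$ is compact and contains $\T$. For $0<\varepsilon_k<r_k$, put
\[
P_k(z)=\Big(1-\Big(\frac{\varepsilon_k}{z-a_k}\Big)^{2m_k}\Big)^{1/2}\quad\text{for }|z-a_k|>\varepsilon_k,
\]
with the principal square root.

On $2\pi$-periodic functions, consider the Banach algebra norm
\[
\Vert v\Vert=\sum_{j\geq0}\frac{\sup|v^{(j)}|}{j!M_j}.
\]
In the smooth case, any admissible $M$ will do here. As $\varepsilon_k\to0$, the function $P_k(e^{it})-1$ tends uniformly to $0$ in a fixed complex strip around the real axis. Since $M_j^{1/j}\to\infty$, Cauchy's inequality shows that its norm tends to $0$. We can therefore fix $\varepsilon_k$ so that
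\begin{equation}\label{small}
\Vert P_k(e^{it})-1\Vert\leq2^{-k},\qquad|P_k-1|+|P_k'|\leq2^{-k}\ \text{ on }\C\setminus\Delta_k.
\end{equation}
Then $P=\prod_kP_k$ converges uniformly on $K$, together with the derivatives of its partial products. It has no zero on $K$, it is holomorphic near $\T\setminus E$, and $P(e^{it})$ is of class $\cC$.

The pole of $P_k^2$ at $a_k$ is exactly cancelled by the zero of $f^2$. Hence
\[
D(z)=zf(z)^2\prod_{k\geq1}P_k(z)^2
\]
is holomorphic in $\D$. Its zeros are all simple: they are the origin and $2m_k$ points in each $\Delta_k$. By the maximum principle in the discs $\Delta_k$, we have $D(z)\to0$ as $z$ approaches $E$. Thus $D$ is continuous on $\overline\D$, with $D(e^{it})=g(t)^2$, where
\[
g(t)=e^{it/2}f(e^{it})P(e^{it}),\qquad t\in\R/4\pi\mathbb{Z}.
\]
The function $g$ is of class $\cC$, satisfies $g(t+2\pi)=-g(t)$, and vanishes exactly on $E_0\cup(E_0+2\pi)$.

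\smallskip
\noindent(ii) \textit{Correction by a Cauchy integral.}
Let $\chi$ be of class $\cC$, with compact support in $(-\pi,\pi)$ and equal to $1$ on $[-t_0,t_0]$. Apply lemma \ref{cauchy} to the density $\chi(t)g(t)$ on an arc of $\T$. We obtain $H_+\in\cA(\D)$ and $H_-\in\cA(\C\setminus\overline\D)$ such that
\begin{equation}\label{jump}
g(t)-H_+(e^{it})=-H_-(e^{it})\quad\text{for }|t|\leq t_0.
\end{equation}
Put
\[
X=\big\{(z,w)\in\D\times\C\,;\,(w+H_+(z))^2=D(z)\big\}.
\]
As $D$ has zeros, all of them simple, $X$ is a connected complex submanifold. Its closure is the union of $X$ and of the closed curve
\[
c(t)=\big(e^{it},\,g(t)-H_+(e^{it})\big),\qquad t\in\R/4\pi\mathbb{Z}.
\]
Above a neighborhood of a point of $\T\setminus E$, the set $\overline X$ consists of two disjoint graphs, smooth up to $\T$. Let $|t|<t_0$ and $t\notin E_0$. By \eqref{jump} and Morera's theorem, the graph through $c(t)$ continues holomorphically across $\T$ as the graph of $-H_-$.

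\smallskip
\noindent(iii) \textit{Displacement of one boundary arc.}
Let $\beta\geq0$ be of class $\cC$ on $\R/4\pi\mathbb{Z}$, supported in $(-t_0,t_0)$ and equal to $1$ near $E_0$. Define
\[
\Gamma(t)=\big(e^{\beta(t)+it},\,-H_-(e^{\beta(t)+it})\big)\ \text{ for }|t|\leq t_0,\qquad\Gamma(t)=c(t)\ \text{ otherwise}.
\]
By \eqref{jump}, the two formulas agree where $|t|\leq t_0$ and $\beta(t)=0$. So $\Gamma$ is of class $\cC$. Its first coordinate is $e^{\beta(t)+it}$, hence it is regular.

Suppose $\Gamma(t)=\Gamma(t')$ with $t\neq t'$. The first coordinate gives $t'=t+2\pi$ and $\beta(t)=\beta(t')$, and this common value must be $0$. The second coordinate then gives $g(t)=-g(t)$. Thus $t$ or $t'$ belongs to $E_0$, where $\beta=1$, a contradiction. So $\Gamma$ is a Jordan curve.

Now put
\begin{gather*}
\Omega=\{\rho e^{it}\,;\,|t|<t_0,\ 1\leq\rho<e^{\beta(t)}\},\qquad Y=\{(z,-H_-(z))\,;\,z\in\Omega\setminus E\},\\
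\Sigma=X\cup Y,\qquad E^*=\{\Gamma(t+2\pi)\,;\,t\in E_0\}.
\end{gather*}
A point of the graph of $-H_-$ over $\Omega$ lies on $\Gamma$ only if it is of the form $c(t)$ and equals $c(t+2\pi)$. This forces $t\in E_0$. Hence $\Sigma\cap\Gamma=\emptyset$. Every point $c(t)$ belongs to $Y$ or to $\Gamma$, so that $\overline\Sigma=\Sigma\cup\Gamma$.

By the last part of step (ii), $\Sigma$ is a complex submanifold of $\C^2\setminus\Gamma$, and $\overline\Sigma$ is a smooth embedded surface with boundary $\Gamma$ near each point of $\Gamma\setminus E^*$. Since $E$ is nowhere dense in $\T$, each component of $Y$ is attached to $X$. Thus $\Sigma$ is connected.

\smallskip
\noindent(iv) \textit{Area and boundary of $\Sigma$.}
The radii $\rho<1$ for which the circle $|z|=\rho$ meets some $\overline{\Delta_k}$ form a set of finite measure for $d\rho/(1-\rho)$, by the choice of the $r_k$. So there are radii $\rho$ arbitrarily close to $1$ for which it meets none. For these, $X\cap\{|z|\leq\rho\}$ is a compact surface bounded by the curve
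\[
c_\rho(t)=\big(\rho e^{it},\ \rho^{1/2}e^{it/2}(fP)(\rho e^{it})-H_+(\rho e^{it})\big).
\]
The uniform convergence on $K$ in step (i) shows that $c_\rho\to c$ in the $\cC^1$ norm. The area of this surface is the integral over $c_\rho$ of a primitive of $\omega$, so it remains bounded. Passing to the limit in Stokes' formula, we see that $X$ has finite area and that $\partial[X]=[c]$.

As $H_-$ is smooth on $\{|z|\geq1\}$, the graph $Y$ has finite area, and $\partial[Y]=[\Gamma]-[c]$. Thus $\Sigma$ spans $\Gamma$, and (a) follows from proposition \ref{calib}.

\smallskip
\noindent(v) \textit{Topology near $E^*$.}
Let $p=(\zeta,w_0)\in E^*$. It is the only point of the compact set $\overline\Sigma$ above $\zeta$. Hence the sets $U_r=\{(z,w)\,;\,|z-\zeta|<r\}$ cut out a basis of neighborhoods of $p$ in $\overline\Sigma$.

The convex set $\D\cap\{|z-\zeta|<r\}$ contains infinitely many zeros of $D$. It therefore contains relatively compact smooth Jordan domains enclosing an arbitrarily large number $N$ of zeros, with none on the boundary. The part of $X$ above such a domain is connected, has Euler characteristic $2-N$, and has at most two boundary circles. Its genus is at least $(N-2)/2$. So $\Sigma\cap U_r$ has infinite genus. In particular $\Sing\Sigma=E^*$, which gives (b).

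For small $r$, the surface $\Sigma\cap U_r$ is also connected, being the union of a connected double cover and of a connected graph attached to it. Suppose that $[\Sigma]=T_1+T_2$ near $p$, without cancellation and with $\partial T_1=0$. Then $T_1$ is supported in $\overline\Sigma$. By the constancy theorem, it equals $k[\Sigma]$ in $U_r$ for some constant $k$, and $k[\Gamma]=\partial T_1=0$ forces $k=0$. So $p$ is singular for $T_2=[\Sigma]$, and (c) is proved.
\end{proof}

\subsection{Consequences for Plateau's problem}

\begin{cor}\label{plateau}
Let $M$ be admissible and satisfy \eqref{K}, for instance $M_j=j!^{s-1}$ with $s>2$. There is a Jordan curve $\Gamma$ of class $\cC_M$ in Euclidean $\R^4$ whose unique minimizer is a connected embedded surface $\Sigma$ of infinite genus, regular at all boundary points but one. Moreover, let $S$ be a compact connected Riemann surface with boundary, of any genus, and let $u:S\to\R^4$ be a weakly conformal $\cC^1$ map sending $\partial S$ homeomorphically onto $\Gamma$. Then the area of $u$ is strictly greater than that of $\Sigma$.
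\end{cor}

\begin{proof}
The first assertion follows from lemma \ref{point} and theorem \ref{main}. For the second, orient $S$ so that $u_\#[S]$ has boundary $[\Gamma]$. The area of $u$ is at least $\int_Su^*\omega=\area\Sigma$. In case of equality, $u$ is holomorphic and $u_\#[S]=[\Sigma]$ by uniqueness. Then $u:u^{-1}(\Sigma)\to\Sigma$ is a proper holomorphic map of degree one, hence a biholomorphism. This is impossible, since an open subset of $S$ has finite genus.
\end{proof}

\section{Sharpness for complex curves}

\subsection{Local structure along the boundary}

A complex curve with real-analytic boundary has finite topology, as has been known since Wermer's work \cite{Wer}. To go further we use the trace functions of \cite{Wer} and \cite{HL}, and keep track of their regularity.

\begin{lem}\label{local}
Let $V$ be a complex curve spanning a Jordan curve $\Gamma\subset\C^n$ of class $\cC$, and let $p\in\Gamma$. There are affine coordinates $(z,w)\in\C\times\C^{n-1}$ centered at $p$, and a product $U=\Delta\times W$ of a disc and a ball centered at $0$, with the following properties.\\
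(i) The set $\Gamma\cap U$ is a graph $w=\varphi(z)$ over an arc $\gamma$ which divides $\Delta$ into two domains $\Delta_+$ and $\Delta_-$. Above them, $V\cap U$ is a branched covering with $k+1$ and $k$ sheets respectively, for some $k\geq0$.\\
(ii) There are non-zero functions $D_\pm\in\cA(\Delta_\pm)$ such that the sheets are distinct above any point of $\Delta_\pm$ where $D_\pm\neq0$.\\
(iii) Near a point of $\gamma$ where $D_+\neq0$, the sheets on each side are disjoint graphs, smooth up to $\gamma$. One of those above $\Delta_+$ ends on $\Gamma$, and the others continue holomorphically into those above $\Delta_-$. The corresponding point of $\Gamma$ is regular.
\end{lem}

\begin{proof}
A generic linear function $z$ is non-zero on the tangent to $\Gamma$ at $p$, and is non-constant on each of the countably many irreducible components of $V$. Near $p$, the hyperplane $z=0$ then meets the compact set $V\cup\Gamma$ in a countable set. Choose a small $W$ such that $\{0\}\times\partial W$ misses $V\cup\Gamma$. For $\Delta$ small enough, $\overline\Delta\times\partial W$ also misses it, and $\Gamma\cap U$ is a graph over an arc $\gamma$. Let $\Delta_+$ be the left side of $\gamma$.

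Above $\Delta_\pm$, the projection of $V\cap U$ is proper, hence a branched covering with $k_\pm$ sheets $w_i^\pm(z)$. For a polynomial $q$ on $\C^{n-1}$, define a bounded holomorphic function on $\Delta\setminus\gamma$ by
\[
S_q(z)=\sum_{i=1}^{k_\pm}q(w_i^\pm(z))\quad\text{for }z\in\Delta_\pm.
\]
Test the identity $\partial[V]=[\Gamma]$ in $U$ on the form $\psi(z)q(w)\,dz$, with $\psi\in\cC_c^\infty(\Delta)$. Since $dq\wedge dz$ vanishes on $V$, we get
\[
\int_\Delta S_q\,\frac{\partial\psi}{\partial\bar z}\,d\bar z\wedge dz=\int_\gamma\psi\,q(\varphi)\,dz.
\]
Fix a cut-off function $\chi$ of class $\cC$ on $\gamma$, equal to $1$ near $0$. The Cauchy integral of $\chi\,q(\varphi)$ satisfies the same identity for $\psi$ supported near $0$. So it differs from $S_q$ by a function holomorphic in a fixed neighborhood of $0$. After shrinking $\Delta$, lemma \ref{cauchy} shows that $S_q$ is of class $\cA$ on each side, and that
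\begin{equation}\label{trace}
S_q^+-S_q^-=q(\varphi)\quad\text{on }\gamma.
\end{equation}
The choice $q=1$ gives $k_+=k_-+1$, which proves (i).

Let $\lambda$ be a linear form which separates the points of one unbranched fiber on each side. Put
\[
D_\pm=\prod_{i<l}\big(\lambda(w_i^\pm)-\lambda(w_l^\pm)\big)^2,
\]
an empty product being $1$. This is a polynomial in the functions $S_{\lambda^j}$, whence (ii).

Since all the $S_q$ are continuous up to $\gamma$, the fibers, counted with multiplicity, have limits on $\gamma$ from each side. By \eqref{trace}, the limit from $\Delta_+$ is the limit from $\Delta_-$ with the point $\varphi(z)$ added. Where $D_+\neq0$, the form $\lambda$ thus separates the points of both limit fibers. The functions $\lambda(w_i^\pm)$ are then simple roots of polynomials with coefficients smooth up to $\gamma$, so they are smooth up to $\gamma$. The same holds for the $w_i^\pm$, which are obtained from the sums $\sum_iw_i^\pm\lambda(w_i^\pm)^j$, $0\leq j<k_\pm$, by solving a Vandermonde system.

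Apart from the sheet with boundary value $\varphi$, the sheets match in pairs along $\gamma$, and Morera's theorem glues them. As $z$ is an open map on $V$, there are no further points of $V\cap U$ above $\gamma$. This proves (iii).
\end{proof}

\subsection{The threshold for finite topology}

We say that a complex curve $V$ spanning $\Gamma$ has \emph{finite topology} if, after removal of a finite set, $V\cup\Gamma$ is a smooth surface with boundary, homeomorphic to a compact surface with finitely many points removed.

\begin{thm}\label{threshold}
Let $M$ be admissible and $n\geq2$. The following conditions are equivalent.\\
(i) Every complex curve spanning a Jordan curve of class $\cC_M$ in $\C^n$ has finite topology.\\
(ii) The series in \eqref{K} diverges.\\
In particular, (i) holds for the Gevrey class of order $s$ if and only if $s\leq2$.
\end{thm}

\begin{proof}
If the series converges, corollary \ref{plateau} contradicts (i). Assume that it diverges, and apply lemma \ref{local} at a point $p\in\Gamma$. Each of $\Delta_\pm$ contains a disc tangent to $\gamma$ at $0$. By lemma \ref{point}, neither $D_+$ nor $D_-$ is flat at $0$. Taylor's formula then shows that, after shrinking $\Delta$, they have no zero in $\overline{\Delta_\pm}\setminus\{0\}$.

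Above $\Delta\setminus\{0\}$, the set $(V\cup\Gamma)\cap U$ is therefore a smooth surface made of $2k+1$ graphs over the two half-discs. Along each of the two arcs of $\gamma\setminus\{0\}$, one graph ends on $\Gamma$ and the others are glued in pairs. The graphs thus form finitely many cycles and one chain. Each cycle is a punctured disc, and the chain is a half-disc punctured at a boundary point. Since the fibers have a finite limit set as $z\to0$, each piece tends to a single point at its puncture.

Consequently $p$ has a punctured neighborhood in $V\cup\Gamma$ which is smooth and is a finite disjoint union of such pieces. The same is true at each point of $V$, by the local structure of analytic curves. By compactness, $V\cup\Gamma$ has only finitely many non-smooth points. Removing them and filling in each puncture separately gives a compact surface with boundary.
\end{proof}

\begin{exam}
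Let $M_{j+1}/M_j=(j+1)\log^b(j+e)$ with $b\geq0$. The class $\cC_M$ contains the Gevrey class of order $2$ and is contained in all those of higher order. Infinite genus occurs in it exactly when $b>2$.
\end{exam}

\subsection{Size of the boundary singular set}

We use a parametrization of $\Gamma$ by $\T$ to speak of Beurling-Carleson subsets of $\Gamma$. The notion is invariant under diffeomorphisms.

\begin{thm}\label{size}
(i) If a complex curve $V$ spans a smooth Jordan curve, then $\Sing V$ is empty or is a Beurling-Carleson set. Conversely, up to a diffeomorphism of the circle, every Beurling-Carleson set is the boundary singular set of a complex curve spanning a smooth Jordan curve in $\C^2$, with all its points genuine.\\
(ii) There is a smooth Jordan curve in Euclidean $\R^4$ whose unique minimizer has a set of genuine boundary singularities of Hausdorff dimension $1$.\\
(iii) Let $s>2$. If a complex curve $V$ spans a Jordan curve of Gevrey order $s$, then
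\[
\dim\Sing V\leq\frac{s-2}{s-1}.
\]
Every smaller non-negative value is attained in $\C^2$ by a set of genuine singularities.
\end{thm}

\begin{proof}
We begin with the two necessary conditions, which are local. In the situation of lemma \ref{local}, the projection of $\Sing V\cap U$ is contained in the zero set $Z$ of $D_+$ on $\gamma$. Since $D_+$ is bounded, holomorphic and non-zero, and $\gamma$ is smooth, $\log|D_+|$ is locally integrable on $\gamma$. We also have $|D_+|\leq C\dist(\cdot,Z)$ on $\gamma$. Hence $\log\dist(\cdot,Z)$ is locally integrable, which gives the first assertion of (i).

In the Gevrey case, let $Z'$ be the set of non-isolated points of $Z$. The restriction of $D_+$ to $\gamma$ is of Gevrey order $s$, and it vanishes to infinite order on $Z'$. Taylor's formula, used at the optimal order, gives
\[
|D_+|\leq C\exp\big(-c\dist(\cdot,Z')^{-1/(s-1)}\big)\quad\text{on }\gamma.
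\]
So $\dist(\cdot,Z')^{-1/(s-1)}$ is locally integrable. On a compact subarc, the $\varepsilon$-neighborhood of $Z'$ therefore has length $O(\varepsilon^{1/(s-1)})$, and $Z'$ is covered by $O(\varepsilon^{-(s-2)/(s-1)})$ arcs of length $\varepsilon$. Since $Z\setminus Z'$ is countable, the bound in (iii) follows.

The existence statements in (i) and (iii) follow from theorem \ref{main}, combined respectively with the theorem of Taylor and Williams and with lemma \ref{cantor}.

For (ii), take the symmetric Cantor set in an arc of $\T$ whose $2^j$ arcs of generation $j$ have length $2^{-j}(j+1)^{-2}$. It has length zero, and the mass distribution principle shows that its dimension is $1$. The gaps of generation $j$ have length comparable to $2^{-j}j^{-3}$. Their contribution to the integral of $|\log\dist|$ is thus $O(j^{-2})$. So this is a Beurling-Carleson set, and (i) applies.
\end{proof}

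\begin{rem}
Let $\Sigma$ be the surface of theorem \ref{size} (ii), and let $m\geq3$. The product $\Sigma\times\R^{m-2}$ is calibrated by $\omega\wedge dx_1\wedge\dots\wedge dx_{m-2}$. It is therefore locally area-minimizing in $\R^{m+2}$, with smooth boundary $\Gamma\times\R^{m-2}$. By the argument of step (v), the points of $\Sing\Sigma\times\R^{m-2}$ are genuine singularities, and they form a set of dimension $m-1$. So the bound $m-2$ fails in every dimension $m\geq2$. In all our examples, however, the singular set has $(m-1)$-dimensional measure zero.
\end{rem}

\begin{prob}
Does the order $2$ remain the threshold for minimizers which are not complex curves? If every minimizer for a Jordan curve of Gevrey order $2$ has finite genus, then White's conjecture follows. By corollary \ref{plateau}, no higher order is possible in such a statement.
\end{prob}

\end{document}
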